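\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{Endogenous Precipices and Explicit Monotone Formulas for Majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Majority has small monotone formulas, but Valiant's construction of them is probabilistic. The known deterministic constructions use sorting networks, and their size bounds are polynomials of degree in the thousands. The obstacle to derandomization is fragility: Valiant's formula detects a single vote only because it is tuned to the edge of a precipice. We let a conservation law hold the computation at that edge, so that sampling of constant accuracy suffices. Our main result is a deterministic polynomial-time algorithm that outputs monotone formulas of size $O(n^{6.81})$ for majority and for every other threshold function.
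\end{abstract}

\maketitle

\section{Introduction}

A formula that computes the majority of $n$ bits must notice a change in any one of them when the vote is close. If the formula may use only AND and OR gates, it cannot count in binary, and it is not obvious that polynomial size is possible.

Two classical arguments show that it is. Valiant (1984) attaches random variables to the leaves of a deep AND--OR tree and obtains size $O(n^{5.3})$, with no efficient way known to certify the result. Ajtai, Koml\'os and Szemer\'edi (1983) give a deterministic sorting network of depth $c\log_2 n$, which unfolds into a formula of size $n^c$. Even after the improvements of Paterson (1990) and Chv\'atal (1992), the constant $c$ is about $1830$. This leaves a longstanding question: can one \emph{deterministically} construct monotone formulas for majority whose exponent is comparable to Valiant's?\footnote{Partial derandomizations and alternatives are studied by Hoory, Magen and Pitassi (2006), Cohen et al.\ (2013), and Dobrokhotova-Maikova, Kozachinskiy and Podolskii (2024).}

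Our construction has a parallel in the work of Elliott, Golub and Leduc (2023). They study organizations in which a task needs all of several inputs, each available from any of several providers. The reliability of such an AND--OR tree has a precipice, and at its edge even a negligible contributor matters. Nobody tunes their organization to the edge: an equilibrium condition holds it there. The price is that a small shortfall makes production collapse.

Valiant's formula also works at the edge of a precipice, but it is placed there from outside. The density of ones in its early layers must be right to within about $1/n$. Deterministic sampling of that accuracy costs a power of $n$, and paying this at layer after layer gives superpolynomial size.

We make the operating point endogenous. Whenever we form an AND of two wires we also keep their OR, so the number of ones is conserved. Most wires soon become predictable and are set aside. When the vote is close, conservation forces the remaining wires to be nearly balanced, which is where the next AND--OR trees are designed to operate. A sampling error then delays progress but does not change the count. Fragility also becomes useful, because our formula is an OR of terms each of which fails whenever even one vote is missing.

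The result is a deterministic construction of size $O(n^{6.81})$. To our knowledge, it is the first explicit construction of polynomial size that does not use a logarithmic-depth sorting network. It does not reach Valiant's exponent, and its hidden constant is very large.

Our approach draws on the analysis of butterfly tournaments (Leighton and Plaxton, 1998), on polarization (Ar{\i}kan, 2009), and on the combination of a large expander with small optimal objects (Reingold, Vadhan and Wigderson, 2002). The resemblance to Elliott, Golub and Leduc is conceptual, and none of their theorems is used. Section 4.1 describes what is borrowed from the other lines of work.

\section{A comparator-based model of counting}

\subsection{Model}

\subsubsection{Wires and targets}
A \emph{monotone formula} is a binary tree of AND and OR gates with variables at the leaves. Its \emph{size} is the number of leaves. Constants may be used,since they can be eliminated without increasing size. For $1\le t\le n$, the threshold function $T^n_t$ equals $1$ on $x\in\{0,1\}^n$ exactly when the number of ones $|x|$ is at least $t$. Majority is the case $t=\lfloor n/2\rfloor+1$.

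We work with wires carrying bits. Each wire has a fixed \emph{target} in $\{0,1\}$, and the wires with a given target form a \emph{side}. A wire whose value differs from its target is an \emph{error}. The \emph{balance} of a set of wires is the sum of their values minus the sum of their targets. Equivalently, it is the number of errors on side $0$ minus the number on side $1$.

A \emph{network} is a sequence of operations of three kinds. A \emph{comparator} replaces the values $y,y'$ on two wires by $y\wedge y'$ and $y\vee y'$. A \emph{permutation} moves values among wires. An \emph{insertion} adds a wire carrying a constant equal to its target. Every operation preserves the total balance.

Each output of a network unfolds into a monotone formula. The \emph{multiplicity} of the network is the largest number of occurrences of one input in all these formulas together. Equivalently, it is the largest number of paths from one input to the outputs. Multiplicity is submultiplicative when networks are run in sequence. For networks run on disjoint wires, it is the maximum of the separate multiplicities.

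\subsubsection{An illustration}
Let $n=4$ and $t=2$. Compare $x_1$ with $x_2$ and $x_3$ with $x_4$, and send the two ORs to side $1$. The AND of that side is $(x_1\vee x_2)\wedge(x_3\vee x_4)$. It rejects every input with fewer than two ones and accepts four of the six inputs with exactly two. A second network, giving $(x_1\vee x_3)\wedge(x_2\vee x_4)$, accepts the other two. The OR of the two terms computes $T^4_2$.

\subsubsection{From networks to formulas}
Give target $1$ to $t$ of the $n$ input wires, so that the balance is $|x|-t$. A network \emph{resolves} $x$ if it ends with no errors on input $x$.

\begin{lemma}\label{lem:cover}
Suppose each $x$ with $|x|=t$ is resolved by at least one of $R$ networks, all of multiplicity at most $\Phi$. Then the OR, over these networks, of the AND of all outputs on side $1$ computes $T^n_t$ and has size at most $nR\Phi$.
\end{lemma}

\subsection{Sensitivity of a network to its inputs}

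Suppose a group of wires carries independent bits of mean $z$. Pair them and apply comparators. The ANDs form a group of mean $z^2$ and the ORs a group of mean $2z-z^2$. Repeating this produces one AND--OR tree for each sequence of choices. Their reliability curves average to the identity, but most of them are close to $0$ or $1$ at any given $z$. Only the trees whose precipice lies near $z$ remain undecided, and only those need further layers.

The next lemma quantifies this at $z=1/2$. Put
\[
\mu_0=1/\log_2(6/5)=3.8017\ldots
\]

\begin{lemma}\label{lem:precipice}
Fix $\mu\in(\mu_0,4)$. For every sufficiently small $\delta>0$ there is a network without insertions on $N\le\delta^{-\mu}$ wires such that: (i) $N$ is a power of two and each side has $N/2$ wires; (ii) the multiplicity is at most $\delta^{-(\mu-1)}$; (iii) on a uniformly random input, the expected number of errors at the end is at most $\delta N$.
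\end{lemma}

This network needs an input that is both balanced and random. We now explain how to supply these two properties deterministically.

\section{Endogenizing the operating point}

\subsection{A construction in stages}

By Lemma \ref{lem:cover}, we need only handle inputs of balance zero. For these, the two sides have equally many errors at all times. If we collect nearly all errors into equally many wires from each side, the collected wires have density close to $1/2$. This holds whatever $t$ is and whatever mistakes were made earlier.

To imitate randomness, we work in stages. Each stage reduces a bound on the number of errors by a large constant factor $K$. It has a constant number of versions, indexed by a \emph{seed}, and every admissible input must be served by some seed. The family in Lemma \ref{lem:cover} consists of all sequences of seeds.

A stage first spreads the errors almost evenly over blocks of constant size, using an explicit expander. Most blocks then inherit the global balance to good accuracy. Within each block, the stage collects the errors and applies Lemma \ref{lem:precipice}. The remaining random choices concern a constant number of wires, so a short list of choices that works for every local input can be found by exhaustive search.

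Some errors are left on wires that have been set aside. We group these wires into classes by age, move their errors back toward the blocks at every stage, and track progress with a weighted error count.

\subsection{Size analysis}

Up to factors whose exponents can be made arbitrarily small, a stage needs $K^2$ seeds for spreading and $K$ seeds within blocks, and has multiplicity $K^{\mu-1}$. There are about $\log_K n$ stages. Lemma \ref{lem:cover} therefore suggests size
\[
n\cdot n^{2}\cdot n\cdot n^{\mu-1}=n^{\mu+3}.
\]
Section 5 justifies this calculation.

\begin{definition}[Explicitness]
A family of formulas for $T^n_t$ is \emph{explicit} if a deterministic algorithm, given $n$ and $t$, outputs the formula in time polynomial in $n$.
\end{definition}

Our main result is the following.

\begin{proposition}\label{prop:main}
\leavevmode
\begin{enumerate}
\item[(a)] There are explicit monotone formulas for $T^n_t$ of size $O(n^{6.81})$, uniformly in $t$. In particular, this holds for majority.
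\item[(b)] For every fixed $\epsilon>0$, there are explicit monotone formulas for $T^n_t$ of size $O(t^{5.81}n^{1+\epsilon})$.
\end{enumerate}
\end{proposition}

The construction is both robust and fragile. A stage tolerates misplaced wires, since later stages recover them. In contrast, when a finished network resolves an input, every one of the $t$ ones is pivotal for its term: removing any of them makes the balance negative, and the term fails.

\section{Discussion and Extensions}

\subsection{Connections and contrasts with other constructions}

Amplification by AND--OR networks goes back to Moore and Shannon (1956). Valiant (1984) applied it to majority, and Boppana (1989) obtained size $O(t^{4.3}n\log n)$ for $T^n_t$, again probabilistically. Proposition \ref{prop:main}(b) is an explicit counterpart of the latter bound, with larger exponents. When negations are allowed, arithmetic gives explicit formulas of small polynomial size (Sergeev, 2012). Taking an OR of one-sided terms, one for each arrangement of the inputs, is a familiar device for threshold functions (Friedman, 1986).

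Lemma \ref{lem:precipice} is assembled from known ideas. Its recursion describes the butterfly tournament of Leighton and Plaxton (1998) and the erasure channel in Ar{\i}kan (2009). Test functions of the kind we use appear in Hassani, Alishahi and Urbanke (2014) and Mondelli, Hassani and Urbanke (2016). The saving from stopping decided branches is the one behind the pruned decoding trees of Mondelli et al.\ (2021). We include a proof that can be checked by hand.

Recovering misplaced elements with geometrically weighted counts is an idea of Ajtai, Koml\'os and Szemer\'edi (1983). Our spreading step follows the zig-zag approach to extractors and condensers (Reingold, Vadhan and Wigderson, 2002; Capalbo et al., 2002). The contribution here is the deterministic stage built from these ingredients, with control of both its seeds and its multiplicity.

\subsection{Depth and secret sharing}

A monotone formula $F$ of size $L\ge2$ has a subformula $G$ of size between $L/3$ and $2L/3$. Let $F_0$ and $F_1$ be the results of replacing $G$ by $0$ and by $1$. Then $F=F_0\vee(G\wedge F_1)$. Applying this standard step recursively gives depth $2\log_{3/2}L+O(1)$. Hence majority has explicit monotone circuits of fan-in two and depth at most $24\log_2 n+O(1)$.

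Benaloh and Leichter (1990) turn a monotone formula into a secret-sharing scheme with one share per leaf, in which the secret is recovered by adding a subset of the shares. Proposition \ref{prop:main}(b) gives such threshold schemes with $O(t^{5.81}n^{1+\epsilon})$ shares and a deterministically constructed sharing pattern.

\subsection{Limits of the method}

The exponent we obtain is $\mu+3$, up to an arbitrarily small loss, so a sharper version of Lemma \ref{lem:precipice} would improve it. The true exponent of that recursion is about $3.6$ (Hassani, Alishahi and Urbanke, 2014). Matching Valiant's bound explicitly would therefore also require fewer seeds, and we leave this open. Our family of networks does not yield a single sorting network.

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
If all outputs on side $1$ equal $1$, the balance is nonnegative, so $|x|\ge t$. Every $x$ with $|x|=t$ is accepted by the term of a network that resolves it. By monotonicity, so is every heavier input. Each term has at most $n\Phi$ leaves.
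\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:precipice}]
Define $(\mathcal Tf)(z)=\frac12[f(z^2)+f(2z-z^2)]$ and $g_\beta(z)=(z(1-z))^\beta$. For $0<z<1$,
\[
\frac{\mathcal Tg_\beta(z)}{g_\beta(z)}=\frac{a^\beta+b^\beta}{2},
\qquad a=z(1+z),\quad b=(1-z)(2-z).
\]

We first show that $\mathcal Tg_{2/3}\le\frac56g_{2/3}$. Put $v=z(1-z)\in(0,1/4]$ and $S=a^{2/3}+b^{2/3}$. Then $ab=v(2+v)$ and $Q:=a^2+b^2=4-12v+2v^2$, and
\[
S^2-Q/S=3(ab)^{2/3}.
\]
The left side increases with $S$. So $S\le5/3$ follows if $(5/3)^3-Q\ge5(ab)^{2/3}$. For any $c>0$, the AM--GM inequality gives $(ab)^{2/3}\le 2ab/(3c)+c^2/3$. It thus suffices to find, for each $v$, a $c$ such that
\[
p_c(v)=\frac{17}{27}-\frac{5c^2}{3}+\Big(12-\frac{20}{3c}\Big)v-\Big(2+\frac{10}{3c}\Big)v^2\ge0 .
\]
Each $p_c$ is concave, so the following values cover all cases.
\[
\begin{array}{c|c|c}
c&\text{interval}&p_c\text{ at the endpoints}\\ \hline
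1/2&[0,\,1/12]&23/108,\quad 1/24\\
2/3&[1/12,\,1/5]&1/144,\quad 2/225\\
4/5&[1/5,\,1/4]&67/1350,\quad 407/4320
\end{array}
\]

Choose $\nu\in(\mu_0,\mu)$ and $\beta\in(0,1/2)$ with $\nu(1+\beta)<\mu$. Let $\lambda=2^{-1/\nu}>5/6$. As $z$ tends to $0$ or $1$, the ratio $\mathcal Tg_\beta/g_\beta$ tends to $2^{\beta-1}<\lambda$. Away from these endpoints $g_{2/3}$ is bounded below. Hence $\psi=g_\beta+C_0g_{2/3}$ satisfies $\mathcal T\psi\le\lambda\psi$ for a large enough constant $C_0$.

Let $Z_j$ be the Markov chain with transition operator $\mathcal T$ and $Z_0=1/2$. On $I=(\delta/2,1-\delta/2)$ we have $\psi\ge(\delta/4)^\beta$. Markov's inequality gives
\begin{equation}\label{eq:undecided}
\Prob(Z_j\in I)\le C\delta^{-\beta}2^{-j/\nu},
\end{equation}
where $C$ does not depend on $\delta$ or $j$. Let $h$ be the least $j$ for which the right side is at most $\delta$. Put $N=2^h=O(\delta^{-\nu(1+\beta)})$.

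Start with one group of $N$ wires at level $0$, of mean $1/2$. Whenever a group at a level below $h$ has mean in $I$, pair its wires and split it into its ANDs and its ORs. The wires within a group depend on disjoint inputs, so they are independent. Each input occurs exactly once in each group. The multiplicity is therefore the number of terminal groups, which is one more than the number of split groups. By \eqref{eq:undecided}, it is at most
\[
1+\sum_{j<h}2^j\,C\delta^{-\beta}2^{-j/\nu}=1+O(\delta N).
\]
This gives the stated bounds on $N$ and on the multiplicity when $\delta$ is small.

Route terminal groups of mean above $1/2$ to side $1$ and the others to side $0$. A mean at level $j\ge1$ is an odd multiple of $2^{-2^j}$, so there are no ties. By the symmetry $z\mapsto1-z$, each side receives $N/2$ wires. A wire with mean outside $I$ is an error with probability at most $\delta/2$. At most $\delta N$ wires remain, and each is an error with probability at most $1/2$.
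\end{proof}

\subsection*{Constants}
Fix $\mu=3.805$ and an integer $q\ge4$ large enough that
\begin{equation}\label{eq:q}
\frac{q(\mu+2)+23}{q-2}\le5.81 .
\end{equation}
Let $\kappa$ be a power of $4$, sufficiently large in terms of $q$. Put
\[
k=\kappa^q,\qquad \gamma=k^{-q},\qquad K=k^{q-2},\qquad H=4K,\qquad
\theta=2(q+1)KH^q/\gamma .
\]
Let $D=8^j$, where $j$ is least with $(5\sqrt2/8)^{2j}\le\gamma^2/\theta$. Finally, put
\[
A=4D^2k^{12}/\gamma^3,\qquad w=A/\gamma,\qquad B=2(q+1)Kw,\qquad \ell=BH^q=\theta A .
\]
Below, a row will have at most $\ell$ wires and will be cut into $D$ segments or $w$ buckets. A block will be designed for $A$ errors. None of these constants depends on $n$ or $t$. We use repeatedly that $\log\ell=O_q(\log\kappa)$ and $\gamma=1/(Kk^2)$.

We need one result on expanders. For every $m$ there are eight explicit affine permutations of $\mathbb Z_m^2$ whose averaged permutation matrix has operator norm at most $5\sqrt2/8$ on vectors orthogonal to the constants. This is the Margulis--Gabber--Galil construction; see Hoory, Linial and Wigderson (2006, Theorem 8.2). Taking all products of $j$ of them gives, on any set whose size is a perfect square, explicit permutations $\pi_1,\dots,\pi_D$ whose averaged matrix $P$ satisfies
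\begin{equation}\label{eq:expander}
\|Py-\bar y\mathbf 1\|_2^2\le(\gamma^2/\theta)\,\|y\|_2^2 .
\end{equation}
Here and below, a bar denotes the mean of the coordinates.

\subsection*{Networks of constant size}
A \emph{bucket} is a set of $b$ wires on the same side. A \emph{tournament} on it is a balanced knockout tree of comparators that puts the OR (on side $0$) or the AND (on side $1$) on one wire, the \emph{winner}. The other wires are \emph{losers}. A tournament preserves the number of errors, and the winner is an error whenever the bucket contains one. Its multiplicity is at most $2+\log_2 b$.

\begin{lemma}\label{lem:bucket}
Partition wires on one side, containing $a\le m$ errors, uniformly at random into $m$ equal buckets, and run tournaments. The number of errors on losers is stochastically dominated by a $\mathrm{Binomial}(a,a/m)$ variable.
\end{lemma}

\begin{proof}
Place the errors one at a time. We must count those that land in a bucket already holding an error. There are at most $a$ such buckets, and they have fewer free places than the others. So each error does this with conditional probability at most $a/m$.
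\end{proof}

A \emph{block} consists of $(q+1)w$ wires on each side.

\begin{lemma}\label{lem:block}
There is a random network on a block, without insertions, with the following properties.
\begin{enumerate}
\item[(a)] Its multiplicity is always at most $\gamma^{-(\mu-1)}k^{10}$, and it never increases the number of errors by more than $2\kappa^2A$.
\item[(b)] Fix an input with at most $A$ errors and balance $\Delta$. There is a random variable $X\ge0$, determined by the input and the random choices, such that $\E e^{X/k^{11}}\le q+1$ and the final number of errors is at most
\[
3\kappa^2\big(X+\gamma A+2k|\Delta|\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first define a \emph{pass} with parameter $a$, where $a$ is a power of two and $k^{12}\le a\le A$.

Put $m=2\kappa a$, which divides $w$. On each side, run $q+1$ rounds. In each round, partition the wires that have not yet won in this pass uniformly into $m$ equal buckets, and run tournaments. Call the winners of all rounds \emph{live}. There are $L=4(q+1)\kappa a\le\kappa^2a$ live wires, half on each side.

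Next, permute the values on the live wires uniformly at random. Divide the live wires into groups of $N$, half of each group on each side, and apply to each group the network of Lemma \ref{lem:precipice} with $\delta=1/(k\kappa^3)$. This is possible because $N\le\delta^{-4}\le k^8$ is a power of two and so divides $a$.

A pass adds at most $L\le\kappa^2a$ errors. Its multiplicity is at most
\[
(2+\log_2\ell)^{q+1}(k\kappa^3)^{\mu-1}\le k^{\mu-1}\kappa^{10}.
\]

We claim that if a pass starts with at most $a$ errors and $|\Delta|\le a/(2k)$, then
\begin{equation}\label{eq:pass}
\Prob(\text{the pass ends with more than }a/k\text{ errors})\le e^{-a/k^{11}} .
\end{equation}
Let $\eta=a/(k\kappa)$. Suppose that a round on one side starts with at most $a'\le a$ errors. By Lemma \ref{lem:bucket} and the Chernoff bound, it leaves at most $a'/\kappa$ errors on losers, except with probability $e^{-a'/(6\kappa)}$. Apply this with $a'=a,a/\kappa,\dots,a/\kappa^q$. Except with probability $2(q+1)e^{-\eta/6}$, each side has at most $\eta$ errors outside the live wires. On this event the live wires contain $L/2+d$ ones, with $|d|\le|\Delta|+\eta$.

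Condition on the tournaments. We can generate the permuted live values by drawing $U$ uniformly from $\{0,1\}^L$ and then flipping uniformly chosen ones, or zeros, until the weight is $L/2+d$. Comparators do not increase Hamming distance. So the final number of live errors is at most
\[
\mathrm{err}(U)+\big||U|-L/2\big|+|d|,
\]
where $\mathrm{err}(U)$ is the number of errors produced from $U$. This variable is a sum of $L/N$ independent variables in $[0,N]$, and its mean is at most $\delta L\le\eta$. By Hoeffding's inequality, $\mathrm{err}(U)\le2\eta$ and $\big||U|-L/2\big|\le\eta$, except with probability
\[
3e^{-2\eta^2/(LN)}\le3e^{-2a/k^{11}}.
\]
Outside the exceptional events, the total number of errors is at most $|\Delta|+6\eta\le a/k$. Their total probability is at most $(2q+5)e^{-2a/k^{11}}\le e^{-a/k^{11}}$. This proves \eqref{eq:pass}.

Let $a_i=A/k^i$, so that $a_q=\gamma A\ge k^{12}$. The network consists of independent passes with parameters $a_0,\dots,a_{q-1}$. Part (a) follows from the bounds for one pass.

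For (b), let $J$ be the first $i<q$ for which pass $i$ ends with more than $a_{i+1}$ errors, and let $J=q$ if there is none. The final number of errors is at most
\[
a_J+\sum_{i\ge J}\kappa^2a_i\le3\kappa^2a_J .
\]
Define $X=a_J$ if $J<q$ and $|\Delta|\le a_J/(2k)$, and $X=0$ otherwise. In all cases $a_J\le X+\gamma A+2k|\Delta|$. The balance is conserved, so \eqref{eq:pass} gives $\Prob(X=a_i)\le e^{-a_i/k^{11}}$ for each $i<q$. Summing gives the bound on $\E e^{X/k^{11}}$.
\end{proof}

We now replace the random choices by short lists. A \emph{row} is a list of wires on one side whose length is one of $B,BH,\dots,BH^q$. A \emph{bundle} consists of one row of each length on each side. If every row of a bundle is divided into $w$ buckets, the winners form a block. Put
\[
R_1=\kappa/\gamma^2,\qquad R_2=k^{12}/\gamma,\qquad s=4D/\gamma^2 ,
\]
and note that $Ds\le\gamma A$.

\begin{lemma}\label{lem:lists}
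For each row length there are $R_1$ partitions of a row into $D$ equal labelled segments satisfying (a) below. There are also $R_2$ choices satisfying (b) and (c). Each choice consists of a partition into $w$ equal buckets for every row length, together with a realization of the random choices in Lemma \ref{lem:block}.
\begin{enumerate}
\item[(a)] If a row has $y>s$ errors, and $y_i$ of them lie in segment $i$, the average of $\sum_i|y_i-y/D|$ over the partitions is at most $\gamma y$.
\item[(b)] If a row has $z\le A$ errors, the average number of errors on losers is at most $3\gamma z$.
\item[(c)] If a bundle has at most $A$ errors, the average of the variable $X$ for its block of winners is at most $\gamma A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw all entries independently, with uniformly random partitions. We bound the probability that some input violates each property.

For (a), fix a set of $y>s$ positions and signs $\sigma_{r,i}\in\{-1,1\}$. Write $y_{r,i}$ for the count in segment $i$ of partition $r$. For each $r$, the sum $\sum_i\sigma_{r,i}(y_{r,i}-y/D)$ is a centered sum of $y$ draws without replacement from a population of signs. Its moment generating function at $\tau$ is at most $e^{\tau^2y/2}$, by comparison with sampling with replacement (Hoeffding, 1963, Theorem 4). The total over $r$ therefore exceeds $\gamma R_1y$ with probability at most $e^{-\gamma^2R_1y/2}$. There are $2^{DR_1}\le e^{\gamma^2R_1y/4}$ choices of signs. Hence (a) fails with probability at most $\sum_{y\ge1}\ell^ye^{-\kappa y/4}<1$.

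For (b), fix a row with $1\le z\le A$ errors, and let $Y_r$ count the errors on losers under choice $r$. Lemma \ref{lem:bucket} gives $\E e^{Y_r}\le e^{2z^2/w}\le e^{2\gamma z}$. So $\sum_rY_r>3\gamma R_2z$ has probability at most $e^{-\gamma R_2z}$. Hence (b) fails with probability at most
\[
2(q+1)\sum_{z\ge1}\ell^ze^{-k^{12}z}<\tfrac12 .
\]

For (c), fix an input to the bundle. Whatever the buckets are, its winners contain at most $A$ errors. By Lemma \ref{lem:block}(b) and $\gamma A\ge k^{12}$,
\[
\Prob\Big(\sum_rX_r>\gamma AR_2\Big)\le(q+1)^{R_2}e^{-\gamma AR_2/k^{11}}\le e^{-kA/2}.
\]
There are at most $(2(q+1)\ell+1)^A\le e^{\kappa A}$ such inputs. So (c) also fails with probability less than $1/2$.
\end{proof}

These lists are finite objects that do not depend on $n$ or $t$. We fix them, for instance by exhaustive search.

\subsection*{One stage}
Let $M$ be a power of $K$. A \emph{layout at scale $M$} is a partition of the wires into finitely many classes $u=0,1,2,\dots$, such that class $u$ has at most $MBH^u$ wires on each side. If class $u$ contains $e_u$ errors in total, define
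\[
\Psi=\sum_uk^ue_u .
\]
An assignment is \emph{controlled} if its balance is zero and $\Psi\le AM/4$.

\begin{lemma}\label{lem:stage}
Given a layout at scale $M\ge K$, there are $R_1R_2$ networks, each of multiplicity at most $\gamma^{-(\mu-1)}k^{10}\kappa$ and each with a layout at scale $M'=M/K$ on its outputs, such that every controlled assignment is mapped to a controlled assignment by at least one of them.
\end{lemma}

\begin{proof}
The network with seed $(r_1,r_2)$ has five steps.
\begin{enumerate}
\item \emph{Pad.} Insert constants so that each class $u$, up to the larger of $q$ and the last nonempty class, has exactly $MBH^u$ wires per side. Cut each side of class $u$ into rows of length $BH^{\min(u,q)}$. The number of rows is $M_u=MH^{\max(u-q,0)}$, a perfect square.
\item \emph{Spread.} Divide every row into segments by partition $r_1$. Within each side of each class, send segment $i$ of row $v$ to row $\pi_i(v)$, using the permutations in \eqref{eq:expander}.
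\item \emph{Collect.} Divide each new row into $w$ buckets by choice $r_2$, and run tournaments.
\item \emph{Cancel.} The rows with index $v$ in classes $0,\dots,q$ form a bundle. For each of these $M$ bundles, apply the block network of choice $r_2$ to its winners.
\item \emph{Reclassify.} All blocks together form the new class $0$. Losers from class $u$ in step 3 enter class $u+1$. For $u>q$, winners from class $u$ enter class $u-q$.
\end{enumerate}
Step 3 has multiplicity at most $2+\log_2\ell\le\kappa$. With Lemma \ref{lem:block}(a), this gives the multiplicity bound. On each side, the new class $0$ has $(q+1)wM\le M'B$ wires. A new class $u\ge1$ has at most
\[
MBH^{u-1}+MH^uw\le\tfrac14M'BH^u+\tfrac12M'BH^u
\]
wires. So the outputs form a layout at scale $M'$.

Fix a controlled assignment, and let $\E$ denote the average over all seeds. It suffices to prove that the new potential satisfies $\E\Psi'\le AM'/4$.

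\medskip
\emph{The effect of spreading.} Consider one side of class $u$, with $e\le AM/4$ errors. Let $z_v$ be the number of errors in row $v$ after step 2. Call an original row \emph{light} if it has at most $s$ errors. Let $y$ be the vector of original row counts, with the light rows replaced by zero. Write
\[
z_v=l_v+\bar y+\xi_v+\zeta_v ,
\]
where $l_v$ counts the errors arriving from light rows, $\xi=Py-\bar y\mathbf 1$, and $\zeta_v$ is the remainder, which comes from uneven division into segments. Then $0\le l_v\le Ds\le\gamma A$ and $\bar y\le A/4$. By \eqref{eq:expander} and Lemma \ref{lem:lists}(a),
\[
\sum_v\xi_v^2\le(\gamma^2/\theta)\,\ell e=\gamma^2Ae,
\qquad
\E\sum_v|\zeta_v|\le\gamma e .
\]

If $z_v>A$, then $\xi_v+\zeta_v>z_v/2$. So either $\zeta_v>z_v/4$ or $\xi_v>z_v/4>A/4$. In both cases $z_v\le4|\zeta_v|+16\xi_v^2/A$. Therefore
\[
\E\sum_{v:\,z_v>A}z_v\le4\gamma e+16\gamma^2e\le8\gamma e .
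\]
For each fixed $r_1$, Lemma \ref{lem:lists}(b) applies to all the other rows. Adding the two sides, we obtain
\begin{equation}\label{eq:losers}
\E[\text{errors on losers from class }u]\le11\gamma e_u .
\end{equation}

If $u\le q$, there are $M$ rows, and $z_v-\bar z=(l_v-\bar l)+\xi_v+\zeta_v$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:even}
\E\sum_v|z_v-\bar z|\le\gamma AM+\gamma\sqrt{MAe}+\gamma e\le2\gamma AM .
\end{equation}

\medskip
\emph{The new class $0$.} Let $n_v$ be the number of errors in bundle $v$ after step 2, and let $b_v$ be its balance. Each bundle has $2(q+1)$ rows. By \eqref{eq:even}, both $\E\sum_v|n_v-\bar n|$ and $\E\sum_v|b_v-\bar b|$ are at most $4(q+1)\gamma AM$.

Here we use conservation. The total balance is zero, so
\[
M|\bar b|\le\sum_{u>q}e_u\le\gamma\Psi\le\gamma AM .
\]
The balance $\Delta_v$ of block $v$ differs from $b_v$ by at most the number of errors on the losers of its bundle. With \eqref{eq:losers}, this gives
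\begin{equation}\label{eq:balance}
\E\sum_v|\Delta_v|\le(4q+8)\gamma AM .
\end{equation}
Since $\bar n\le A/4$, a bundle with $n_v>A$ has $n_v\le2|n_v-\bar n|$. Hence
\begin{equation}\label{eq:overfull}
\E\sum_{v:\,n_v>A}n_v\le8(q+1)\gamma AM .
\end{equation}

If $n_v>A$, Lemma \ref{lem:block}(a) shows that block $v$ ends with at most $3\kappa^2n_v$ errors. If $n_v\le A$, we use Lemma \ref{lem:block}(b), and for each fixed $r_1$ we bound the average of $X$ by Lemma \ref{lem:lists}(c). Together with \eqref{eq:balance} and \eqref{eq:overfull}, this bounds the number $e_0'$ of errors in the new class $0$:
\[
\E e_0'\le3\kappa^2\gamma AM\big[2+2k(4q+8)+8(q+1)\big]
\le\kappa^3k\gamma AM=\frac{\kappa^3}{k}AM'\le\frac{AM'}8 .
\]

\medskip
\emph{The other classes.} By \eqref{eq:losers} and step 5,
\[
\E\sum_{u\ge1}k^ue_u'\le\sum_u11\gamma k^{u+1}e_u+\sum_{u>q}k^{u-q}e_u
\le12k\gamma\Psi\le\frac{3AM'}{k}\le\frac{AM'}8 .
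\]
Thus $\E\Psi'\le AM'/4$, and some seed achieves this bound. The balance remains zero for every seed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Give target $1$ to the first $t$ input wires. Every $x$ with $|x|=t$ has balance zero and at most $\min(n,2t)$ errors. Suppose we have an initial layout at scale $M_0=K^S$ in which all these inputs are controlled.

Apply Lemma \ref{lem:stage} $S$ times, with every sequence of seeds. This gives $(R_1R_2)^S$ networks. For each $x$ with $|x|=t$, at least one of them ends in a controlled assignment at scale $1$. In that assignment, all errors lie in classes with $k^u\le A$. These classes contain a bounded number of wires, and their balance is zero.

End every network by sorting the wires in these classes, for example by bubble sort, and routing the largest values to side $1$. This multiplies the multiplicity by a constant, and now each $x$ with $|x|=t$ is resolved by some network.

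By \eqref{eq:q}, the number of seeds times the multiplicity of one stage is at most
\[
\frac{\kappa}{\gamma^2}\cdot\frac{k^{12}}{\gamma}\cdot\gamma^{-(\mu-1)}k^{10}\kappa
\le k^{q(\mu+2)+23}\le K^{5.81}.
\]
Lemma \ref{lem:cover} therefore gives a monotone formula for $T^n_t$ of size $O(nM_0^{5.81})$.

For part (a), put all inputs in class $0$ and let $M_0$ be the least power of $K$ that is at least $n$. Then $\Psi\le n\le AM_0/4$ and $M_0\le Kn$. The size is $O(n^{6.81})$.

For part (b), choose $q$ so that also $5.81/(q-2)\le\epsilon$. Put all inputs in class $u=\lceil\log_Hn\rceil$, and let $M_0$ be the least power of $K$ that is at least $tk^u$. This is a layout because $n\le H^u$, and $\Psi\le2tk^u\le AM_0/4$. Since $H\ge k^{q-2}$, we have $M_0=O(tn^{1/(q-2)})$. The size is $O(t^{5.81}n^{1+\epsilon})$.

It remains to check explicitness. In both cases $S=O(\log n)$, and the largest class index is $O(\log n)$ throughout. So there are polynomially many networks, each with polynomially many wires and comparators. Each is written down directly from the fixed lists of Lemma \ref{lem:lists} and the explicit permutations in \eqref{eq:expander}. We propagate constants through each network and then unfold its outputs on side $1$. This takes time polynomial in the sizes of the network and of the resulting formula.
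\end{proof}

\end{document}
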